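\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\ep{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ru}{Ru}
\DeclareMathOperator{\CE}{CE}

\title[$C^1$-small perturbations and symplectic convexity]{Symplectic non-convexity of toric domains under $C^1$-small perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every star-shaped toric domain in $\R^{2n}$, $n\geq 2$, is a $C^1$-limit of toric domains that are not symplectomorphic to convex ones. In particular, there are dynamically convex toric examples arbitrarily $C^1$-close to the round ball. In $\R^4$, symplectic convexity is nowhere dense among dynamically convex toric domains. The obstruction does not involve the Ruelle invariant or capacities. It comes from a uniqueness theorem for the characteristics through almost every boundary point of an arbitrary convex body. If the torus symmetry may be broken, the perturbations can be made $C^{1,\alpha}$-small for every $\alpha<1$, and this range is optimal.
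\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq2$. A \emph{star-shaped domain} in $\R^{2n}=\C^n$ is a set $X=\{H_X\leq 1\}$, where $H_X$ is positively homogeneous of degree $2$, and is smooth and positive away from the origin. The form $\lambda=\frac12\sum(x_idy_i-y_idx_i)$ restricts to a contact form on $\partial X$. We measure the distance between two such domains by the $C^k$- or $C^{1,\alpha}$-norm of $H_X-H_{X'}$ on the unit sphere. The domain is \emph{toric} if $H_X=h\circ\mu$, where
\[ \mu(z)=(\pi|z_1|^2,\dots,\pi|z_n|^2) \]
and $h$ is homogeneous of degree $1$ on $\R^n_{\geq0}$. We then write $X=X_\Omega$ with $\Omega=\{h\leq1\}$. It is \emph{strictly monotone} if all partial derivatives of $h$ are positive on $\R^n_{\geq0}\setminus\{0\}$.

\medskip

We call $X$ \emph{symplectically convex} if it is symplectomorphic, as a manifold with boundary, to a convex domain with smooth boundary. Hofer, Wysocki and Zehnder \cite[Section 3]{HWZ} showed that convex domains with positively curved boundary are \emph{dynamically convex}: all closed Reeb orbits have (lower semicontinuous) Conley--Zehnder index at least $n+1$. Strictly monotone toric domains are also dynamically convex \cite[Proposition 5.8]{CE2}, and in $\R^4$ they are the only dynamically convex toric domains \cite[Proposition 1.8]{GHR}.

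Chaidez and Edtmair separated the two notions of convexity. Put
\[ \CE(X):=\frac{\Ru(X)\cdot T_{\min}(X)}{\Vol(\partial X,\lambda)}, \]
where $\Ru$ is the Ruelle invariant (see Section \ref{sec-twist}) and $T_{\min}$ is the least period of a closed Reeb orbit. For $n=2$ this is the product ${\rm ru}\cdot{\rm sys}^{1/2}$ of \cite{CE1,DGZ}. By \cite{CE1} and \cite[Theorem 1.12]{CE2}, symplectically convex domains satisfy
\begin{equation}\label{eq-CE}
\CE(X)\leq C(n),
\end{equation}
and for $n=2$ there is also a positive lower bound. Dardennes, Gutt and Zhang \cite[Theorem 1.1]{DGZ} proved that any star-shaped toric domain in $\R^4$ can be made to violate either bound by a toric perturbation of small \emph{volume}. One of their operations was extended to concave toric domains of any dimension in \cite[Proposition 1.18]{CE2}. Further toric examples come from the coarse symplectic Banach--Mazur distance \cite{DGRZ,CGH}.

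The perturbations of \cite{DGZ} move the boundary a long way: they cut almost to the origin, or attach a very long spike. Our main result is that one can keep both the boundary and its tangent planes almost fixed, in every dimension.

\begin{thm}\label{thm-main}
Let $X_\Omega\subset\R^{2n}$, $n\geq 2$, be a star-shaped toric domain. There are star-shaped toric domains $X_{\widehat\Omega}$, arbitrarily $C^1$-close to $X_\Omega$, that are not symplectically convex. Moreover, $\widehat\Omega$ can be chosen to agree with $\Omega$ outside any given neighborhood of any given point of $\partial\Omega\cap\R^n_{>0}$.
\end{thm}

One cannot replace $C^1$ by $C^2$, since all domains $C^2$-close to the ball are convex. Our perturbations change $\nabla h$ by a uniformly small amount, so they preserve strict monotonicity. This gives the following strengthening of \cite[Corollary 1.3]{DGZ}.

\begin{cor}\label{cor-dyn}
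Every strictly monotone toric domain in $\R^{2n}$ is a $C^1$-limit of toric domains that are dynamically convex and not symplectically convex. This applies to the round ball, and to every dynamically convex toric domain in $\R^4$.
\end{cor}

In dimension four we obtain more. The \emph{profile} of a toric domain in $\R^4$ is the function $g(s)=h(1-s,s)$ on $[0,1]$. When convex bodies converge, their normals converge almost everywhere. A version of this fact holds for domains that are convex only after unknown symplectic changes of coordinates.

\begin{thm}\label{thm-normals}
Let $g_j$ be the profiles of symplectically convex toric domains in $\R^4$. Suppose that $g_j$ converges uniformly to a positive function $g$ that is differentiable almost everywhere. Then $g_j'\to g'$ in measure.
\end{thm}

\begin{cor}\label{cor-nowhere}
Let $g$ be the profile of a star-shaped toric domain in $\R^4$, and let $\eta>0$. For all sufficiently large integers $k$, the function
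\[ g(s)+\frac{\eta}{k}\sin(ks) \]
has a $C^0$-neighborhood containing no profile of a symplectically convex domain. Consequently, in both the $C^0$- and the $C^1$-topology, symplectic convexity is nowhere dense among star-shaped toric domains in $\R^4$, and also among the dynamically convex ones.
\end{cor}

\begin{rmk}[Comparison with earlier criteria]
For a strictly monotone toric domain in $\R^4$, the formulas of \cite[Sections 2 and 5]{DGZ} read
\[ \CE(X_\Omega)=\frac{g(0)^{-1}+g(1)^{-1}}{\max g\cdot\int_0^1g^{-2}\,ds}. \]
This is $C^0$-continuous in $g$ and equals $2$ for the ball. Every value near $2$ is attained by a convex domain: use ellipsoids, and the profiles $1+ts(1-s)$ for small $t>0$. Hence the Chaidez--Edtmair criterion cannot detect our examples near the four-ball, even with optimal constants. Neither can the criterion of \cite{DGRZ}, which requires a definite coarse distance from all ellipsoids.
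\end{rmk}

If the perturbation need not be toric, the Ruelle invariant becomes effective again, and we can determine the exact range of H\"older exponents.

\begin{thm}\label{thm-twist}
Let $X\subset\R^{2n}$, $n\geq2$, be any star-shaped domain, and let $0<\alpha<1$.
\begin{enumerate}
\item[(i)] For every $\kappa\in\R$ there are star-shaped domains $\widehat X$, arbitrarily $C^{1,\alpha}$-close to $X$, with $\CE(\widehat X)=\kappa$.
\item[(ii)] If $X$ is dynamically convex, then it is a $C^{1,\alpha}$-limit of dynamically convex domains that are not symplectically convex.
\end{enumerate}
For $\alpha=1$ both statements fail when $X$ is the ball.
\end{thm}

The proof of Theorem \ref{thm-twist} twists many small disks. This idea is taken from \cite{ABHS} and \cite{CE1}, whose constructions use a special open book; we carry it out in a flow box of an arbitrary Reeb flow. Edtmair had observed that the non-toric examples of \cite{CE1} are close to the ball in the coarse distance \cite[Remark 1.8]{DGRZ}.

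\medskip

Theorems \ref{thm-main} and \ref{thm-normals} rest on a different mechanism. Convex models of a sequence of domains subconverge to a convex body, in general not smooth. In Section \ref{sec-unique} we show that almost every point of such a body starts only one characteristic. So closed orbits with incommensurable limiting periods cannot both accumulate at a typical point (Section \ref{sec-criterion}). Small oscillations of $\partial\Omega$ force exactly such an accumulation (Sections \ref{sec-main} and \ref{sec-normals}).

\begin{rmk}[What is left open]
We do not know whether the \emph{toric} perturbations in Theorem \ref{thm-main} can always be made $C^{1,\alpha}$-small for some $\alpha>0$, or whether the nowhere density in Corollary \ref{cor-nowhere} holds for $n\geq3$. Our argument uses compactness and gives no explicit value of $k$.
\end{rmk}

\section{Characteristics of convex bodies}\label{sec-unique}

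Put $d=2n$ and let $J$ be multiplication by $i$. We write $B_r$ for the open ball of radius $r$ about $0$, and $|E|$ for the Lebesgue measure of a set $E$. Let $G:\R^d\to\R$ be convex, with subdifferential $\partial G$. A \emph{trajectory} of $G$ is a locally Lipschitz curve $\gamma$ with
\[ \dot\gamma(t)\in J\,\partial G(\gamma(t))\quad\mbox{for almost every $t$.} \]
If $G=H_K$ for a smooth convex domain $K$, the trajectories on $\partial K$ are the Reeb trajectories. For non-smooth $G$, trajectories may branch; see \cite{HK} for a recent study of such dynamics. The goal of this section is the following result.

\begin{thm}\label{thm-unique}
Let $G:\R^d\to\R$ be convex, with $|p|\leq C(1+|x|)$ for all $x$ and all $p\in\partial G(x)$. Then for almost every $x\in\R^d$ there is exactly one trajectory $\gamma:[0,\infty)\to\R^d$ with $\gamma(0)=x$.
\end{thm}

\begin{rmk}
The field $J\nabla G$ is divergence free and locally of bounded variation, so it has a unique regular Lagrangian flow by Ambrosio \cite{Amb}. That is not enough for us, since we must control \emph{all} trajectories from a typical point. Uniqueness in this stronger sense holds for divergence-free $W^{1,p}$ fields with $p>d$ (Caravenna--Crippa \cite{CC}, following a suggestion of Jabin), but fails for general Sobolev fields \cite{BCD}. We combine a one-sided estimate in the spirit of \cite{CC} with anisotropic norms in the spirit of Bouchut \cite{Bou} and Ambrosio \cite{Amb}.
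\end{rmk}

\subsection{Facts on convex functions}
The distributional Hessian of $G$ is a matrix-valued measure $D^2G=Q\,m$. Here $m=\Delta G$ is a non-negative Radon measure, and $Q$ is a Borel field of positive semidefinite matrices of trace $1$. Let $m^s$ be the singular part of $m$. Alberti's theorem \cite{Alb} states that, for a map of bounded variation, the density of the singular part of the derivative with respect to its total variation has rank one almost everywhere. Applied to $\nabla G$, it gives
\begin{equation}\label{eq-rank}
Q(x)=e(x)\otimes e(x),\quad |e(x)|=1,\qquad\mbox{for $m^s$-almost every $x$.}
\end{equation}
We also need two elementary lemmas.

\begin{lemma}\label{lem-limit}
Let convex functions $G_j$ converge locally uniformly to $G$. If uniformly Lipschitz trajectories $\gamma_j$ of $G_j$ converge locally uniformly to $\gamma$, then $\gamma$ is a trajectory of $G$.
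\end{lemma}

\begin{proof}
For $v\in\R^d$ and $a<b$, the subgradient inequality gives
\[ \int_a^b\big(G_j(\gamma_j+v)-G_j(\gamma_j)\big)\,dt\geq\big\langle -J(\gamma_j(b)-\gamma_j(a)),v\big\rangle. \]
Let $j\to\infty$, divide by $b-a$, and let $b\to a$. If $\gamma$ is differentiable at $a$, we get $G(\gamma(a)+v)-G(\gamma(a))\geq\langle-J\dot\gamma(a),v\rangle$ for all $v$.
\end{proof}

\begin{lemma}\label{lem-osc}
Let $F:\R^d\to\R$ be convex, $|z|\leq1$, $p\in\partial F(0)$ and $q\in\partial F(z)$. Then
\[ |q-p|\leq c_d\,\frac{\Delta F(B_3)}{|B_3|},\qquad c_d:=\frac{3^{d+2}}{2}. \]
\end{lemma}

\begin{proof}
After subtracting an affine function, we have $p=0$, $F(0)=0$ and $F\geq0$. Let $\zeta(y)=\max(9-|y|^2,0)$. Since $\langle y,\nabla F(y)\rangle\geq F(y)$ almost everywhere,
\[ 9\,\Delta F(B_3)\geq\int\zeta\,d(\Delta F)=2\int_{B_3}\langle y,\nabla F\rangle\,dy\geq2\int_{B_3}F\,dy. \]
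By Jensen's inequality, $F(y)$ is at most the mean of $F$ over $y+B_1$. Hence $F\leq\frac92\Delta F(B_3)/|B_1|$ on $\overline{B_2}$. If $q\neq0$, we conclude from $|q|\leq F(z+q/|q|)-F(z)\leq\max_{\overline{B_2}}F$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-unique}}
Let $G_j\to G$ be mollifications. They are convex and satisfy the growth condition with a common constant. Gronwall's inequality, the Arzel\`a--Ascoli theorem and Lemma \ref{lem-limit} give a trajectory of $G$ from every point.

Fix $R,T>0$. All trajectories of $G$ or $G_j$ on $[0,T]$ that start in $\overline{B_R}$ stay in a fixed closed ball $W_0$ and are uniformly Lipschitz. Let $Z\subset\overline{B_R}$ be the set of points that start two different trajectories of $G$ on $[0,T]$. By Lemma \ref{lem-limit}, the points that start two trajectories at uniform distance at least $1/k$ form a compact set, so $Z$ is Borel. It suffices to show that $|Z|=0$.

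\medskip
\noindent\emph{Step 1: a measure on trajectories.} Push Lebesgue measure on $\overline{B_R}$ forward to $C([0,T],W_0)$ by the Hamiltonian flow of $G_j$. These measures are supported in a common compact set, so a subsequence converges weakly to a measure $\Pi$. By Lemma \ref{lem-limit}, the support of $\Pi$ consists of trajectories of $G$. The image of $\Pi$ under $\gamma\mapsto\gamma(0)$ is Lebesgue measure on $\overline{B_R}$. The flows of $G_j$ preserve volume, so
\begin{equation}\label{eq-incomp}
\int f(\gamma(t))\,d\Pi(\gamma)\leq\int_{W_0}f\,dx\qquad(0\leq t\leq T)
\end{equation}
for all continuous $f\geq0$, and hence for all Borel $f\geq0$.

\medskip
\noindent\emph{Step 2: an adapted field of norms.} Fix $\ep>0$ and an open ball $W\supset W_0$. Let $\mathfrak p$ be the vector space of symmetric matrices that anticommute with $J$. For $\tau>0$ consider the bounded Borel map
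\[ S_0=-\tau(Q-JQJ^{-1}):W\to\mathfrak p. \]
Where \eqref{eq-rank} holds we have $S_0e=-\tau e$, so $\tr(\exp(2S_0)Q)=\exp(-2\tau)$. Choose $\tau$ with $\exp(-2\tau)\,m^s(W)<\ep$. The map $S_0$ is an $m^s$-almost everywhere limit of uniformly bounded smooth maps $S:\R^d\to\mathfrak p$. By dominated convergence, for one of them $A:=\exp S$ satisfies
\[ \int_W\tr(A^2Q)\,dm^s<\ep. \]
Each $A(x)$ is symmetric and positive definite, with $A^{-1}J=JA$ and $\det A=1$. Truncating the density of the absolutely continuous part of $\tr(A^2Q)\,m$, we find a constant $\Lambda$ and a non-negative measure $\nu$ on $W$ such that
\begin{equation}\label{eq-split}
\tr(A^2Q)\,m\leq\Lambda\,dx+\nu\ \mbox{ on $W$},\qquad\nu(W)<2\ep.
\end{equation}

Let $E(x,r)=x+rA(x)B_3$, an ellipsoid of volume $r^d|B_3|$. From now on $r$ is so small that, for all $x\in W_0$ and $y\in E(x,r)$, we have $y\in W$ and $\|A(y)^{-1}A(x)\|\leq2$. For such $x$ and $y$,
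\begin{equation}\label{eq-compare}
A(x)^2\leq4A(y)^2\qquad\mbox{and}\qquad x\in E(y,2r).
\end{equation}
Put $f_r(x)=\nu(E(x,r))/(r^d|B_3|)$. Fubini's theorem and the second part of \eqref{eq-compare} give
\begin{equation}\label{eq-fr}
\int_{W_0}f_r\,dx\leq2^d\nu(W)\leq2^{d+1}\ep.
\end{equation}

Suppose that $x\in W_0$, $|A(x)^{-1}(y-x)|\leq r$, $p\in\partial G(x)$ and $q\in\partial G(y)$. Apply Lemma \ref{lem-osc} to $F(z)=G(x+rA(x)z)$, and then use \eqref{eq-compare} and \eqref{eq-split}. This yields
\begin{equation}\label{eq-key}
|A(x)(q-p)|\leq\frac{c_d\,r}{|E(x,r)|}\int_{E(x,r)}\tr\big(A(x)^2Q\big)\,dm\leq4c_d\,r\,\big(\Lambda+f_r(x)\big).
\end{equation}
Note that the right-hand side does not depend on $y$.

\medskip
\noindent\emph{Step 3: the cost of branching.} Let $\gamma$ be any trajectory on $[0,T]$ with $\gamma(0)\in Z$. There is a different trajectory $\tilde\gamma$ with the same initial point. The function
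\[ u(t)=\big|A(\gamma(t))^{-1}(\tilde\gamma(t)-\gamma(t))\big| \]
is Lipschitz. By $A^{-1}J=JA$ and \eqref{eq-key}, at almost every $t$ with $u(t)\leq r$ we have
\[ |\dot u(t)|\leq C_1r+4c_d\,r\,\big(\Lambda+f_r(\gamma(t))\big). \]
Here $C_1$ accounts for the derivative of $A(\gamma(t))^{-1}$ and is independent of $r$.

Let $t_0<T$ be maximal with $u=0$ on $[0,t_0]$. For small $r$, let $t_r$ be the first time at which $u=r$. Then $t_r\to t_0$ as $r\to0$. Integrating over $[t_0,t_r]$ and dividing by $r$, we obtain
\[ 1\leq(C_1+4c_d\Lambda)(t_r-t_0)+4c_d\int_0^Tf_r(\gamma(t))\,dt. \]
Therefore $\liminf_{r\to0}\int_0^Tf_r(\gamma(t))\,dt\geq1/(4c_d)$. This holds on a set of curves of $\Pi$-measure $|Z|$. Fatou's lemma, \eqref{eq-incomp} and \eqref{eq-fr} now give
\[ \frac{|Z|}{4c_d}\leq\liminf_{k\to\infty}\int_0^T\!\!\int f_{1/k}(\gamma(t))\,d\Pi(\gamma)\,dt\leq2^{d+1}T\ep. \]
Since $\ep$ was arbitrary, $|Z|=0$. \qed

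\section{A convexity criterion from periods}\label{sec-criterion}

For a star-shaped domain $X$ and a Borel set $E\subset\partial X$, let
\[ \sigma(E)=\big|\{tx \mid x\in E,\ 0<t\leq1\}\big|. \]
A point of $\partial X$ is \emph{$T$-periodic} if the time-$T$ Reeb flow fixes it; $T$ need not be its least period. We first recall a standard lemma (cf.\ \cite[Lemma 3.5]{CE1} and \cite[Section 3]{DGZ}).

\begin{lemma}\label{lem-moser}
If two star-shaped domains $X$ and $K$ are symplectomorphic, there is a diffeomorphism $\partial X\to\partial K$ preserving $\lambda$. It conjugates the Reeb flows and preserves $\sigma$.
\end{lemma}

\begin{proof}
Since $H^1(S^{2n-1};\R)=0$, the symplectomorphism pulls $\lambda|_{\partial K}$ back to $\lambda|_{\partial X}+df$ for some function $f$. Both forms are contact and induce the boundary orientation. Hence $\lambda_s=\lambda|_{\partial X}+s\,df$ is contact for $s\in[0,1]$. If $R_s$ is its Reeb field, the isotopy $\psi_s$ generated by $-fR_s$ satisfies $\psi_s^*\lambda_s=\lambda_0$. Composing with $\psi_1$ gives the required map. Finally, $\sigma$ is the measure $\frac1{n!}\lambda\wedge(d\lambda)^{n-1}$.
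\end{proof}

The next proposition takes the place of \eqref{eq-CE}.

\begin{prop}\label{prop-criterion}
Let $X_j$ be symplectically convex star-shaped domains with $B_a\subset X_j\subset B_b$ for fixed $a,b>0$. Let $E_j\subset\partial X_j$ be Borel sets with $\inf_j\sigma(E_j)>0$, and let $\delta_j\to0$ be positive numbers. After passing to a subsequence, there are connected open sets $U_j\subset\partial X_j$ with the following properties.
\begin{enumerate}
\item[(a)] $U_j$ meets $E_j$, and $\sigma(U_j)>\delta_j$.
\item[(b)] If, along a further subsequence, $U_j$ contains a $T_j$-periodic point and a $T_j'$-periodic point, with $T_j\to T>0$ and $T_j'\to T'>0$, then $T/T'\in\Q$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $K_j$ be a convex domain symplectomorphic to $X_j$. By the theorems of John and Williamson, after an affine symplectomorphism we have
\[ \mathcal E_j\subset K_j\subset2n\cdot\mathcal E_j,\qquad\mathcal E_j=\Big\{\sum_i\pi|z_i|^2/a_{j,i}\leq1\Big\},\quad a_{j,1}\leq\dots\leq a_{j,n}. \]
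Gromov's non-squeezing theorem gives $4n^2a_{j,1}\geq\pi a^2$. Comparing volumes gives $a_{j,1}\cdots a_{j,n}\leq n!\,|B_b|$. So all $a_{j,i}$ lie in a compact subset of $(0,\infty)$. By Blaschke's selection theorem we may assume that $K_j$ converges to a convex body $K$ with $0$ in its interior. Then $H_{K_j}$ converges locally uniformly to the squared gauge function $H$ of $K$, and $|\nabla H_{K_j}|$ is uniformly bounded on $\partial K_j$. By Lemma \ref{lem-moser} we may replace $X_j$ by $K_j$.

The cones $\{tx\mid x\in E_j,\ 0<t\leq1\}$ lie in a fixed ball, and their measures are bounded below. Hence the set of points that lie in infinitely many of them has positive measure. By Theorem \ref{thm-unique}, one such point $x\neq0$ starts a unique trajectory $\gamma:[0,\infty)\to\R^{2n}$ of $H$. By homogeneity we may rescale so that $H(x)=1$. Pass to a subsequence for which the ray through $x$ meets every $E_j$.

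Let $U_j$ be the set of points of $\partial K_j$ that make an angle less than $\beta_j$ with $x$. Then $\sigma(U_j)\geq c\,\beta_j^{2n-1}$ with $c>0$ independent of $j$. So (a) holds for large $j$ if $\beta_j\to0$ slowly enough.

Let $y_j\in U_j$ be $T_j$-periodic, with $T_j\to T>0$. Then $y_j\to x$. By the Arzel\`a--Ascoli theorem, Lemma \ref{lem-limit} and uniqueness, the Reeb trajectories of $y_j$ converge locally uniformly to $\gamma$. Hence $\gamma(t+T)=\gamma(t)$ for all $t\geq0$. In the situation of (b), the same holds for $T'$. If $T/T'$ were irrational, the Euclidean algorithm would give arbitrarily small periods of $\gamma$, so $\gamma$ would be constant. Then $0\in\partial H(x)$, which contradicts $H(x)>H(0)$.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-main}

Let $\Sigma=\{w\in\R^n_{\geq0}\mid\sum w_i=1\}$. We identify functions on $\Sigma$ with their extensions of degree $1$, and $\nabla h$ always denotes the gradient of the extension. We say that $z\in\partial X_\Omega$ lies \emph{over} $w\in\Sigma$ if $\mu(z)$ is a multiple of $w$. The Reeb flow is given by $\dot z_k=2\pi i\,\partial_kh(\mu(z))\,z_k$. Therefore
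\begin{equation}\label{eq-periodic}
T\,\nabla h(w)\in\Z^n\quad\Longrightarrow\quad\mbox{all points over $w$ are $T$-periodic.}
\end{equation}
The map $\mu$ sends Lebesgue measure to Lebesgue measure. So for a Borel set $S\subset\Sigma$,
\begin{equation}\label{eq-measure}
\sigma(\{\mbox{points over $S$}\})=c(n)\int_Sh^{-n}\,dw,
\end{equation}
with a constant $c(n)>0$. Let $p$ be the interior point of $\Sigma$ on the ray through the given point of $\partial\Omega$. We perform two operations near $p$.

\subsection{First operation: flattening}
For small $r>0$, choose $v\in\Q^n$ with $|v-\nabla h(p)|\leq r^2$. By Euler's identity and Taylor's formula, the function $\langle v,w\rangle-h(w)$ is $O(r^2)$, with gradient $O(r)$, within distance $2r$ of $p$. Let $\chi$ be a cutoff on $\Sigma$ that is supported there, equals $1$ within distance $r$ of $p$, and has derivative $O(1/r)$. Then
\[ h_0=h+\chi\cdot(\langle v,\cdot\rangle-h) \]
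is $O(r)$-close to $h$ in $C^1(\Sigma)$. Fix $r$, and fix a closed $(n-1)$-dimensional cube $D\subset\Sigma$ centered at $p$ such that $h_0=\langle v,\cdot\rangle$ on a neighborhood of $D$.

\subsection{Second operation: terracing}
Choose $u\in\Q^n$ close to $v$ and not parallel to it. Choose an integer $N\geq1$ with $Nu,Nv\in\Z^n$. For $c\in D$ put
\[ \tau(c)=N\frac{\langle u,c\rangle}{\langle v,c\rangle}>0,\qquad v_c=\frac{Nu}{\tau(c)}. \]
Then $\langle v_c-v,c\rangle=0$, and $\eta:=\max_{c\in D}|v_c-v|$ tends to $0$ as $u\to v$. Since $u$ and $v$ are not parallel, each level set of $\tau$ has measure zero in $D$. So there is a compact set $F\subset D$ of positive measure on which $\tau$ takes only irrational values.

For $j\geq1$, divide $D$ into $j^{n-1}$ congruent closed cubes $P$. Let $c_P$ be the center of $P$, and let $P'$ be the concentric open cube of half the size. Rescaling one fixed function, we get cutoffs $\chi_P$ that are supported in the interior of $P$, equal $1$ on $P'$, and have derivative $O(j)$. Define on $\Sigma$
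\[ h_j(w)=h_0(w)+\sum_P\chi_P(w)\,\langle v_{c_P}-v,w\rangle. \]
On $P$ we have $\langle v_{c_P}-v,w\rangle=\langle v_{c_P}-v,w-c_P\rangle=O(\eta/j)$. Hence
\[ \|h_j-h_0\|_{C^1(\Sigma)}\leq C\eta, \]
with $C$ independent of $j$ and $u$. Let $X_j$ be the toric domain defined by $h_j$. Choosing first $r$ and then $\eta$ small, we make all $X_j$ as $C^1$-close to $X_\Omega$ as we wish, and the change is confined to the prescribed neighborhood. By Euler's identity, $\nabla h_j$ is also uniformly close to $\nabla h$.

We have $\nabla h_j=v$ on $\partial P$ and $\nabla h_j=v_{c_P}$ on $P'$. By \eqref{eq-periodic},
\begin{equation}\label{eq-two}
\begin{array}{l}
\mbox{points over $\partial P$ are $N$-periodic,}\\
\mbox{points over $P'$ are $\tau(c_P)$-periodic.}
\end{array}
\end{equation}

\subsection{Non-convexity}
We claim that $X_j$ is not symplectically convex for large $j$. Suppose that infinitely many $X_j$ are symplectically convex, and keep only those. Let $E_j\subset\partial X_j$ be the set of points over the cubes $P'$ for which $P$ meets $F$. These cubes $P'$ have total measure at least $2^{1-n}|F|$, so $\inf\sigma(E_j)>0$ by \eqref{eq-measure}. Also by \eqref{eq-measure}, the set of points over any one cube $P$ has $\sigma$-measure at most $\delta_j:=C'j^{1-n}$, for some constant $C'$.

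Let $U_j$ be given by Proposition \ref{prop-criterion}. It contains a point over $P_j'$, for some cube $P_j$ that meets $F$. Since $\sigma(U_j)>\delta_j$, it also contains a point that is not over $P_j$. Being connected, it contains a point over $\partial P_j$. Along a subsequence, $c_{P_j}$ converges to some $c\in F$. By \eqref{eq-two} and Proposition \ref{prop-criterion}(b), the number $\tau(c)/N$ is rational. This contradicts the choice of $F$, and proves Theorem \ref{thm-main} and Corollary \ref{cor-dyn}. \qed

\section{Convergence of normals}\label{sec-normals}

In this section $n=2$, and we parametrize $\Sigma$ by $s\mapsto(1-s,s)$. Each invariant torus now separates the boundary, so we can find periodic tori by the intermediate value theorem. For $m\in\Z^2$ put $\ell_m(s)=m_1(1-s)+m_2s$.

\begin{lemma}\label{lem-critical}
Let $g$ be the profile of a star-shaped toric domain. If $s\in(0,1)$, $\ell_m(s)>0$ and $(\log g)'(s)=(\log\ell_m)'(s)$, then the points over $s$ are $T$-periodic with $T=\ell_m(s)/g(s)$.
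\end{lemma}

\begin{proof}
The function $h/\langle m,\cdot\rangle$ is homogeneous of degree $0$, so it has a critical point at $(1-s,s)$. There $T\nabla h=m$, and \eqref{eq-periodic} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-normals}]
Put $f_j=\log g_j$ and $f=\log g$. It suffices to prove that $f_j'\to f'$ in measure. If this fails, there are $\kappa,\beta>0$ such that, along a subsequence, the sets
\[ S_j=\{s\mid f_j'(s)>f'(s)+3\kappa\} \]
have measure at least $\beta$, or the same holds for the sets $\{f_j'<f'-3\kappa\}$. We treat the first case. The second follows by reversing the inequalities and the sign of $\kappa$.

By the theorems of Lusin and Egorov, there is a compact set $F_0\subset(0,1)$ of measure greater than $1-\beta/2$ on which $f'$ is continuous and the difference quotients of $f$ converge uniformly. For fixed $s_0$, the numbers $(\log\ell_m)'(s_0)$ with $m\in\Z^2$ and $\ell_m(s_0)>0$ are dense in $\R$. So each $s_0\in F_0$ has an open neighborhood $I$ and non-proportional vectors $m,m'\in\Z^2$ such that, for both $\ell=\ell_m$ and $\ell=\ell_{m'}$,
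\begin{equation}\label{eq-between}
\ell>0\ \mbox{ on $I$},\qquad f'+\kappa<(\log\ell)'<f'+2\kappa\ \mbox{ on $I\cap F_0$}.
\end{equation}
Finitely many such sets $I$ cover $F_0$. After passing to a subsequence, one of them satisfies $\inf_j|S_j\cap I\cap F_0|>0$. The ratio $\ell_m/\ell_{m'}$ is rational at only countably many points. Hence there is a compact set $F\subset I\cap F_0$ on which this ratio is irrational and for which $\inf_j|S_j\cap F|>0$.

Choose positive numbers $r_j\to0$ with $\|f_j-f\|_{C^0}/r_j\to0$. Apply Proposition \ref{prop-criterion} to the sets $E_j$ of points over $S_j\cap F$, with $\delta_j=Cr_j$. The projection of $U_j$ to $[0,1]$ is an interval containing a point $s_j\in S_j\cap F$. If $C$ is large, \eqref{eq-measure} shows that its length exceeds $2r_j$. So it contains a closed interval $I_j$ of length $r_j$ with endpoint $s_j$. For large $j$ we have $I_j\subset I\cap(0,1)$.

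Let $\ell$ be $\ell_m$ or $\ell_{m'}$. By \eqref{eq-between}, the derivative of $f_j-\log\ell$ at $s_j$ is greater than $\kappa$. Its difference quotient over $I_j$ is
\[ f'(s_j)-(\log\ell)'(s_j)+o(1)\leq-\kappa+o(1). \]
So for large $j$ its derivative vanishes somewhere in $I_j$. Pass to a subsequence with $s_j\to s\in F$. By Lemma \ref{lem-critical}, the sets $U_j$ contain periodic points with periods tending to $\ell_m(s)/g(s)$ and to $\ell_{m'}(s)/g(s)$. The ratio of these numbers is irrational, which contradicts Proposition \ref{prop-criterion}(b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-nowhere}]
Put $\hat g_k=g+\frac\eta k\sin(ks)$. Suppose that, for infinitely many $k$, the function $\hat g_k$ is a uniform limit of profiles of symplectically convex domains. By Theorem \ref{thm-normals}, for each large such $k$ one of these profiles $g_k$ satisfies
\[ \|g_k-\hat g_k\|_{C^0}<1/k\qquad\mbox{and}\qquad\big|\{|g_k'-\hat g_k'|>1/k\}\big|<1/k. \]
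Then $g_k\to g$ uniformly. A second application of Theorem \ref{thm-normals} gives $g_k'\to g'$ in measure. Hence $\eta\cos(ks)\to0$ in measure along these $k$, which is false.

The function $\hat g_k$ is $\eta$-close to $g$, together with its derivative. Strict monotonicity means that $g-sg'>0$ and $g+(1-s)g'>0$ on $[0,1]$, and this persists when $\eta$ is small. The statements on nowhere density follow.
\end{proof}

\section{Non-toric perturbations}\label{sec-twist}

\subsection{Ruelle invariant}
Let $\rho:\widetilde{\rm Sp}(2n)\to\R$ be the homogeneous rotation quasimorphism, normalized to lift $\frac1{2\pi}\arg\det_\C$ on ${\rm U}(n)$. We use the following standard properties \cite{BG,SZ}; see also \cite[Section 2]{CE2}.
\begin{itemize}
\item It is continuous, conjugation invariant, and zero on paths of unipotent matrices.
\item There is a constant $D_n$ with $|\rho(\Phi\Psi)-\rho(\Phi)-\rho(\Psi)|\leq D_n$.
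\item Up to a uniformly bounded error, $2\pi\rho(\Phi)$ is the total change of $\arg\det_\C$ of a Lagrangian frame transported by the path $\Phi$.
\end{itemize}

Let $Y=\partial X$, with contact structure $\xi$. The Liouville and Reeb fields identify $\xi\oplus\C$ with the trivial bundle $\C^n$. Under this identification, the linearized Reeb flow, extended by the identity on $\C$, is the linearized Hamiltonian flow of $H_X$. In any symplectic trivialization of $\xi\oplus\C$ it defines elements $\Phi_T(y)\in\widetilde{\rm Sp}(2n)$. Up to a dimensional normalization, the Ruelle invariant of \cite{CE2} is
\[ \Ru(X)=\lim_{T\to\infty}\frac1T\int_Y\rho(\Phi_T(y))\,\lambda\wedge(d\lambda)^{n-1}. \]
It does not depend on the trivialization, as $Y$ is simply connected. The expression at time $T$ differs from its limit by at most $D_n\Vol(Y,\lambda)/T$, so $\Ru$ is continuous in smooth families. A closed orbit $\gamma$ of period $T$ satisfies
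\begin{equation}\label{eq-CZ}
{\rm CZ}(\gamma)\geq2\rho(\Phi_T(\gamma(0)))-(n-1).
\end{equation}

\subsection{Twisting in a flow box}
Assume that all closed orbits on $Y$ are non-degenerate, which is a $C^\infty$-dense condition. Then some point $y_0\in Y$ is not periodic. Fix a trivialization of $\xi\oplus\C$ and a number $L>\max(1,T_{\min}(X))$.

Take Darboux coordinates $(t,z)\in\R\times\C^{n-1}$ centered at $y_0$, in which $\lambda=dt+\lambda_0$. Here $\lambda_0$ is the standard Liouville form of $\C^{n-1}$. Let $P=[0,t_1]\times B$, where $B$ is a closed ball about $0$. If $P$ is small enough, every orbit that leaves $P$ stays outside for time at least $L$; otherwise $y_0$ would be periodic. We also take $P$ so small that the fixed trivialization and the coordinate trivialization differ on $P$ by a nearly constant matrix.

For small $r>0$, choose disjoint closed balls of radius $r$ in the interior of $B$, with centers $Z_k$, that fill a fraction of $B$ bounded below independently of $r$. Let $b:\R\to[-1,0]$ be smooth and non-decreasing, with $b(0)=-1$ and $b=0$ on $[1,\infty)$. Let $\chi\geq0$ be smooth, supported in $(0,t_1)$, with integral $1$. For $M\in\R$ put
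\[ G(t,Z)=Mr^2\chi(t)\sum_kb\big(|Z-Z_k|^2/r^2\big). \]
Give the point $\sqrt s\cdot y(t,z)\in\R^{2n}$ the coordinates $(s,t,Z)$, where $Z=\sqrt s\,z$. In these coordinates $\lambda=s\,dt+\lambda_0$ and $Y=\{s=1\}$. Replace $P$ by the graph $\widehat P=\{s=1-G(t,Z)\}$.

For bounded $M$ we have $\|G\|_{C^1}=O(r)$ and $\|G\|_{C^2}=O(1)$. Apply the implicit function theorem to $s=1-G(t,\sqrt s\,z)$. For small $r$, it shows that the new hypersurface bounds a star-shaped domain $X_{M,r}$, and that $H_{X_{M,r}}-H_X$ obeys the same two bounds. By interpolation,
\begin{equation}\label{eq-holder}
\|H_{X_{M,r}}-H_X\|_{C^{1,\alpha}(S^{2n-1})}=O(r^{1-\alpha}).
\end{equation}

The characteristics of $\widehat P$ are directed by $\partial_t+J\nabla_ZG$. So an orbit that enters at a point $Z$ of the $k$-th ball is rotated about $Z_k$ through the angle
\[ \theta(Z)=2Mb'\big(|Z-Z_k|^2/r^2\big). \]
Set $\theta=0$ outside the balls. Closed orbits that meet $P$ or $\widehat P$ have period at least $L$, and the other closed orbits are unchanged. Hence
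\begin{equation}\label{eq-Tmin}
T_{\min}(X_{M,r})=T_{\min}(X).
\end{equation}

On both $P$ and $\widehat P$, projection along the characteristics identifies the contact planes symplectically with the tangent spaces $\C^{n-1}$ of the slices $\{t={\rm const}\}$. We use this to transfer the fixed trivialization to $\partial X_{M,r}$. In the coordinate $Z$, the linearized flow during one passage through $\widehat P$ is a reparametrization of the path
\[ e^{iu\theta}({\rm Id}+uN),\quad0\leq u\leq1,\qquad N(\zeta)=d\theta(\zeta)\,i(Z-Z_k). \]
Since $N^2=0$, the properties of $\rho$ give
\begin{equation}\label{eq-passage}
\Big|\rho(\mbox{one passage})-\frac{n-1}{2\pi}\,\theta(Z)\Big|\leq C_n,
\end{equation}
where $C_n$ depends only on $n$.

\subsection{Proof of Theorem \ref{thm-twist}}
(i) We may assume that $X$ is non-degenerate. An orbit segment of duration $t$ outside $\widehat P$ is a segment of the original flow, so it has $|\rho|\leq C(1+t)$, with $C$ independent of $M$ and $r$. A segment of duration $T$ enters $\widehat P$ at most $T/L+1$ times. Cutting it at the entries and exits and using \eqref{eq-passage}, we find
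\[ \Big|\rho(\Phi_T(y))-\frac{n-1}{2\pi}\sum_{\rm entries}\theta\Big|\leq C'T+C_{M,r}, \]
with $C'$ independent of $M$ and $r$. The flux of the contact volume through the entry face is $(d\lambda_0)^{n-1}$. So the integral of the sum over all $y$ equals $T\int_B\theta\,(d\lambda_0)^{n-1}$. It follows that
\[ |\Ru(X_{M,r})-c_rM|\leq C'\Vol(\partial X_{M,r},\lambda), \]
where $c_r$ is a fixed positive multiple of the total volume of the small balls. In particular $\inf_rc_r>0$.

As $r\to0$, the contact volume tends to that of $Y$, uniformly for bounded $M$. By \eqref{eq-Tmin}, there is therefore $M_0$ such that $\CE(X_{-M_0,r})<\kappa<\CE(X_{M_0,r})$ for all small $r$. By continuity, $\CE(X_{M,r})=\kappa$ for some $|M|\leq M_0$. Now \eqref{eq-holder} proves (i).

\medskip

(ii) If $X$ is not symplectically convex, there is nothing to prove. Otherwise Lemma \ref{lem-moser} identifies $(Y,\lambda)$ with the boundary of a convex domain $K$. After corresponding $C^\infty$-small perturbations of $K$ and $X$, we may assume that the flow is non-degenerate and that $D^2H_K\geq c\cdot{\rm Id}$ for some $c>0$. Use the trivialization coming from $K\subset\C^n$.

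Along the linearized flow of $H_K$, the derivative of $\arg\det_\C$ of a Lagrangian frame is the trace of $D^2H_K$ on the plane that the frame spans. This trace is at least $nc$. Hence the unperturbed flow satisfies
\[ \rho(\Phi_t(y))\geq c_1t-c_2\qquad(t\geq0), \]
with $c_1,c_2>0$ independent of $L$ and $P$.

Let $M\geq0$, so that $\theta\geq0$. By \eqref{eq-passage}, a closed orbit on $\partial X_{M,r}$ that passes $k\geq1$ times through $\widehat P$ has
\[ \rho\geq k\,(c_1L-c_2-C_n-2D_n). \]
Choose $L$ so that the bracket is at least $n$. By \eqref{eq-CZ}, these orbits have index at least $n+1$. The remaining closed orbits are orbits of $\partial K$, and they have index at least $n+1$ by \cite{HWZ}. So $X_{M,r}$ is dynamically convex. By the proof of (i), it violates \eqref{eq-CE} for some fixed large $M$ and all small $r$. Together with \eqref{eq-holder}, this proves (ii).

\medskip

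Finally, a domain that is $C^{1,1}$-close to the ball has $D^2H>0$. It is therefore convex and satisfies \eqref{eq-CE}, so both statements fail for $\alpha=1$. \qed

\begin{thebibliography}{99}

\bibitem{ABHS} A.~Abbondandolo, B.~Bramham, U.~Hryniewicz and P.~Salom\~ao, \emph{Sharp systolic inequalities for Reeb flows on the three-sphere}, Invent. Math. \textbf{211} (2018), 687--778.

\bibitem{Alb} G.~Alberti, \emph{Rank one property for derivatives of functions with bounded variation}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{123} (1993), 239--274.

\bibitem{Amb} L.~Ambrosio, \emph{Transport equation and Cauchy problem for BV vector fields}, Invent. Math. \textbf{158} (2004), 227--260.

\bibitem{BG} J.~Barge and \'E.~Ghys, \emph{Cocycles d'Euler et de Maslov}, Math. Ann. \textbf{294} (1992), 235--265.

\bibitem{Bou} F.~Bouchut, \emph{Renormalized solutions to the Vlasov equation with coefficients of bounded variation}, Arch. Ration. Mech. Anal. \textbf{157} (2001), 75--90.

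\bibitem{BCD} E.~Bru\`e, M.~Colombo and C.~De Lellis, \emph{Positive solutions of transport equations and classical nonuniqueness of characteristic curves}, arXiv:2003.00539.

\bibitem{CC} L.~Caravenna and G.~Crippa, \emph{A directional Lipschitz extension lemma, with applications to uniqueness and Lagrangianity for the continuity equation}, arXiv:1812.06817.

\bibitem{CE1} J.~Chaidez and O.~Edtmair, \emph{3D convex contact forms and the Ruelle invariant}, arXiv:2012.12869.

\bibitem{CE2} J.~Chaidez and O.~Edtmair, \emph{The Ruelle invariant and convexity in higher dimensions}, arXiv:2205.00935.

\bibitem{CGH} D.~Cristofaro-Gardiner and R.~Hind, \emph{On the large-scale geometry of domains in an exact symplectic 4-manifold}, preprint, 2023.

\bibitem{DGRZ} J.~Dardennes, J.~Gutt, V.~G.~B.~Ramos and J.~Zhang, \emph{Coarse distance from dynamically convex to convex}, arXiv:2308.06604.

\bibitem{DGZ} J.~Dardennes, J.~Gutt and J.~Zhang, \emph{Symplectic non-convexity of toric domains}, arXiv:2203.05448.

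\bibitem{GHR} J.~Gutt, M.~Hutchings and V.~G.~B.~Ramos, \emph{Examples around the strong Viterbo conjecture}, J. Fixed Point Theory Appl. \textbf{24} (2022), article 41.

\bibitem{HK} P.~Haim-Kislev, \emph{Dynamical extensions of Zoll to nonsmooth convex bodies}, arXiv:2511.16644.

\bibitem{HWZ} H.~Hofer, K.~Wysocki and E.~Zehnder, \emph{The dynamics on three-dimensional strictly convex energy surfaces}, Ann. of Math. \textbf{148} (1998), 197--289.

\bibitem{SZ} D.~Salamon and E.~Zehnder, \emph{Morse theory for periodic solutions of Hamiltonian systems and the Maslov index}, Comm. Pure Appl. Math. \textbf{45} (1992), 1303--1360.

\end{thebibliography}

\end{document}
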